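# Approximate nearest neighbors in fixed dimension below the $\varepsilon^{-d/2}$ trade-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $(1+\varepsilon)$-approximate nearest neighbor searching in $\mathbb R^d$, with $d$ fixed, the best known data structures have (space per point) $\times$ (query time) about $\varepsilon^{-d/2}$. We show that this trade-off is not optimal at any interior point. For every $\theta\in[0,1]$ we obtain space $n\,\varepsilon^{-\theta^2d/2-o(1)}$ and query time $O(\log n)+\varepsilon^{-(1-\theta)^2d/2-o(1)}$. The structure is deterministic and can be built in time nearly linear in its size. As a result, the exponent of $1/\varepsilon$ for bichromatic closest pair and bottleneck spanning trees drops from $d/4$ to $d/8$. The main tool is an incidence bound between a convex function and its conjugate, which we derive from Plancherel's theorem.

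## 1. Introduction

Throughout, $d$ is a constant and $0<\varepsilon\le 1/2$. The notation $O^*(\cdot)$ hides a factor $2^{O(\sqrt{\log(1/\varepsilon)})}=\varepsilon^{-o(1)}$. We use the real RAM with the floor and logarithm operations customary for quadtrees [15, Ch. 2].

Let $S\subset\mathbb R^d$ have $n$ points. An *$\varepsilon$-nearest neighbor* of $q$ is a point $p\in S$ with $|p-q|\le(1+\varepsilon)\operatorname{dist}(q,S)$.

### Previous results

Arya, Malamatos and Mount [8] gave space–time trade-offs based on approximate Voronoi diagrams, together with lower bounds specific to that model. The best known trade-off is due to Arya, da Fonseca and Mount [5]:
$$\text{space } O(nm),\qquad \text{query time } O\!\left(\log n+\frac1{m\,\varepsilon^{d/2}}\right),$$
for $\log\frac1\varepsilon\le m\le \varepsilon^{-d/2}/\log\frac1\varepsilon$. Thus space $n\varepsilon^{-\theta d/2}$ gives query time about $\varepsilon^{-(1-\theta)d/2}$.

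For offline problems such as bichromatic closest pair, Arya and Chan [4] lowered the exponent of $1/\varepsilon$ from about $d/2$ to about $d/3$. Arya, da Fonseca and Mount [6], and independently Chan [13], lowered it to about $d/4$. For any constant $\alpha>0$, the bounds in [6] are:

- expected time $O(n\varepsilon^{-d/4-\alpha})$ for bichromatic closest pair;
- expected time $O(\varepsilon^{-d/4-\alpha}n\log n)$ for a tree approximating both the minimum bottleneck tree and the minimum spanning tree;
- time $O(n\log\frac1\varepsilon+\varepsilon^{-(d-1)/2-\alpha})$ for the diameter.

If only the total length of the tree matters, Höckendorff, Hommelsheim, Sohler and Yue [16] recently obtained expected time $O(n\log n+n\varepsilon^{-1+1/(\lceil d/2\rceil+1)-\alpha})$.

To our knowledge, neither the product $\varepsilon^{-d/2}$ nor the exponent $d/4$ has been improved since 2017. We show that neither is optimal.

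### New results

**Theorem 1.** For every $\theta\in[0,1]$ there is a deterministic data structure for $\varepsilon$-nearest neighbor queries with
$$\text{space } O^*\big(n\,\varepsilon^{-\theta^2d/2}\big),\qquad \text{query time } O(\log n)+O^*\big(\varepsilon^{-(1-\theta)^2d/2}\big).$$
It can be built in time $O(n\log n)+O^*(n\,\varepsilon^{-\theta^2d/2})$.

Both coefficients $\theta$ and $1-\theta$ of the previous trade-off are squared. For example, query time $\varepsilon^{-d/8}$ previously required space $n\varepsilon^{-3d/8}$, and now requires about $n\varepsilon^{-d/8}$.

**Theorem 2.** For $n$ points in $\mathbb R^d$, the following can be computed deterministically in time $O(n\log n)+O^*(n\,\varepsilon^{-d/8})$:

(a) the bichromatic closest pair and the Hausdorff distance of two point sets, within a factor $1+\varepsilon$;

(b) the diameter, within a factor $1-\varepsilon$;

(c) a spanning tree whose $i$-th shortest edge is, for every $i$, at most $1+\varepsilon$ times the $i$-th shortest edge of a Euclidean minimum spanning tree.

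The term $O(n\log n)$ can be dropped for the diameter and, in expected time, for bichromatic closest pair.

The tree in (c) approximates the minimum bottleneck tree. It also approximates the total length, and improves the exponents $\frac23,\frac23,\frac34$ of [16] for $d=3,4,5$ to $\frac38,\frac12,\frac58$. Part (b) improves on [6] when $n$ is below about $\varepsilon^{-3d/8+1/2}$. We do not claim that the new exponents are optimal, and we have not optimized constants.

Both theorems follow from a result on upper envelopes. Let $B$ be the closed Euclidean unit ball, and write an affine function as $h(y)=x_h\cdot y+h(0)$. We call $x_h$ its *slope*.

**Theorem 3.** Let $H$ be a family of $n$ affine functions on $\mathbb R^d$ with slopes in $B$, and let $\theta\in[0,1]$. In deterministic time and space $O^*(n\,\varepsilon^{-\theta^2d/2})$ one can build a structure with the following property. Given $y\in B$, it returns in time $O^*(\varepsilon^{-(1-\theta)^2d/2})$ some $h\in H$ with $h(y)\ge\max_{h'\in H}h'(y)-\varepsilon$.

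### Approach

Our construction resembles the way Arya, da Fonseca and Mount [7] treat two convex bodies at once in their work on intersection detection and Minkowski sums. They pass to a dual upper envelope, access it only through evaluations, recover the relation between the bodies by convex minimization, and choose the fattening map for the *pair* of bodies.

We treat the data as one body and the possible queries as the other. Convex minimization over the envelope yields a gap function $G(x,y)$ between slopes and queries. We partition both sides into classes according to $G$. Then we fatten each resulting pair of a data set and a query region, and recurse. Only coarse precision is needed at each step, so the minimization can be done on a grid.

The classes are analogues of Macbeath regions, or of balls in the Hilbert metric [1, 5]. Recursing after rescaling such regions appears in [6], and volume duality of the kind in Lemma 5 appears in [3].

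There are two new ingredients. First, at precision $\delta$, the number of *incident pairs* of classes is $O(\delta^{-d/2})$ (Lemma 6). This is the same as the familiar bound on the number of regions on one side alone. Second, a recursion with a moving degree threshold turns this sparsity into the squared exponents (Section 4).

## 2. The incidence bound

Fix a finite nonempty family $H$ with slopes in $B$, and let $\Omega=2B$. For $x,y\in\Omega$ define
$$\psi(y)=\max_{h\in H}h(y),\qquad \phi(x)=-\min_{y\in\Omega}\big(\psi(y)-x\cdot y\big),\qquad G(x,y)=\phi(x)+\psi(y)-x\cdot y .$$
The following properties hold on $\Omega\times\Omega$. They are symmetric in the two variables.

- **(G1)** $G\ge0$, and $G$ is convex and 4-Lipschitz in each variable separately.
- **(G2)** For each $x$ there is a $y$ with $G(x,y)=0$, and for each $y$ there is such an $x$.
- **(G3)** $(x-x')\cdot(y-y')=G(x,y')+G(x',y)-G(x,y)-G(x',y')$.

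Indeed, $\psi$ is convex and 1-Lipschitz, and $\phi$ is convex and 2-Lipschitz. Nonnegativity, the first half of (G2), and (G3) follow directly from the definitions. The second half of (G2) follows from
$$h\in H,\ \ h(y)=\psi(y)\quad\Longrightarrow\quad G(x_h,y)=0. \tag{1}$$
To see (1), note that $\psi(y')-x_h\cdot y'\ge h(0)$ for all $y'$, with equality at $y'=y$.

The first lemma is a complex interpolation argument in the style of Stein [18].

**Lemma 4.** For $t>0$ and nonnegative $f_1,f_2\in L^2(\Omega)$,
$$\iint_{\{G\le t\}}f_1(x)f_2(y)\,dx\,dy\ \le\ e\,(2\pi t)^{d/2}\,\|f_1\|_2\,\|f_2\|_2 .$$

*Proof.* For $z\in\mathbb C$ let
$$F(z)=\iint_{\Omega\times\Omega}e^{-zG(x,y)}f_1(x)f_2(y)\,dx\,dy .$$
Since $G$ is bounded and $f_1,f_2\in L^1(\Omega)$, the function $F$ is entire. Since $G\ge 0$, it is bounded on $\operatorname{Re}z\ge0$. For real $\tau\neq0$,
$$F(i\tau)=\iint e^{i\tau x\cdot y}\,\big(e^{-i\tau\phi(x)}f_1(x)\big)\,\big(e^{-i\tau\psi(y)}f_2(y)\big)\,dx\,dy .$$
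The integral over $y$ is a Fourier transform evaluated at $\tau x$. By Plancherel's theorem, its $L^2(\mathbb R^d)$ norm as a function of $x$ is $(2\pi/|\tau|)^{d/2}\|f_2\|_2$. By Cauchy–Schwarz,
$$|F(i\tau)|\le(2\pi/|\tau|)^{d/2}\|f_1\|_2\|f_2\|_2 .$$

So the entire function $z^dF(z)^2$ has modulus at most $(2\pi)^d\|f_1\|_2^2\|f_2\|_2^2$ on the imaginary axis. It grows at most polynomially in the right half-plane. By the Phragmén–Lindelöf principle, the same bound holds throughout that half-plane. Take $z=1/t$, and use $e^{-G/t}\ge 1/e$ on $\{G\le t\}$. ∎

Now fix $0<\delta\le1$ and put $g=G+\delta$. Define
$$\mu(x)=\operatorname{vol}\{y\in\Omega:G(x,y)\le2\delta\},\qquad \nu(y)=\operatorname{vol}\{x\in\Omega:G(x,y)\le2\delta\}.$$
Lemma 4 with $f_1=\mu$, $f_2=1$ and $t=2\delta$ gives $\|\mu\|_2^2\le O(\delta^{d/2})\,\|\mu\|_2$. The same argument applies to $\nu$. Hence
$$\|\mu\|_2=O(\delta^{d/2}),\qquad \|\nu\|_2=O(\delta^{d/2}). \tag{2}$$

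**Lemma 5.** There is a constant $c=c(d)>0$ such that every $x\in B$ has a convex set $M(x)\subseteq\Omega$ satisfying:

(i) $\frac12g(x,y)\le g(x',y)\le\frac32g(x,y)$ for all $x'\in M(x)$ and $y\in\Omega$;

(ii) $\int_{M(x)}\mu\ge c\,\delta^d$.

Symmetrically, every $y\in B$ has a set $N(y)\subseteq\Omega$ with the same properties in the second variable, with $\nu$ in place of $\mu$.

*Proof.* We use only (G1)–(G3), so it suffices to construct $M(x)$. Choose $y_0\in\Omega$ with $G(x,y_0)=0$. Let
$$P=\{y\in\Omega:G(x,y)\le\delta\},\qquad W=\{\xi:\ |\xi\cdot(y-y')|\le\delta/4\ \text{ for all }y,y'\in P\},$$
and set $M(x)=x+W$. The set $P$ is convex, and $W$ is a scaled polar of the Minkowski sum $P\oplus(-P)$.

The ball $(1-\frac\delta{16})y_0+\frac\delta{16}\Omega$ lies in $\Omega$ and within distance $\delta/4$ of $y_0$. By (G1) it lies in $P$. Its diameter is $\delta/4$, so $W\subseteq B$ and $M(x)\subseteq\Omega$.

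(i) Let $\xi\in W$, $y\in\Omega$ and $\lambda=\delta/g(x,y)\in(0,1]$. By convexity,
$$G\big(x,\,y_0+\lambda(y-y_0)\big)\le\lambda G(x,y)\le\delta.$$
So both $y_0$ and $y_0+\lambda(y-y_0)$ lie in $P$, and therefore
$$|\xi\cdot(y-y_0)|\le g(x,y)/4 . \tag{3}$$
Put $\beta=G(x+\xi,y_0)\ge0$. By (G3),
$$G(x+\xi,y)-G(x,y)=\beta-\xi\cdot(y-y_0). \tag{4}$$
Choose $y_1\in\Omega$ with $G(x+\xi,y_1)=0$. Applying (4) and (3) at $y_1$ gives
$$\beta\le g(x,y_1)/4-G(x,y_1)\le\delta/4.$$
Hence the right side of (4) has absolute value at most $\delta/4+g(x,y)/4\le g(x,y)/2$. This proves (i).

(ii) For $x'\in M(x)$ and $y\in P$, part (i) gives $g(x',y)\le3\delta$, that is, $G(x',y)\le 2\delta$. So $\mu\ge\operatorname{vol}P$ on $M(x)$.

By John's theorem there are a point $o$ and an origin-centered ellipsoid $\mathcal E$ with $o+\mathcal E\subseteq P\subseteq o+d\mathcal E$. Then $W\supseteq\frac{\delta}{8d}\mathcal E^\circ$, where $\mathcal E^\circ$ is the polar ellipsoid. Thus
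$$\int_{M(x)}\mu\ \ge\ \operatorname{vol}W\cdot\operatorname{vol}P\ \ge\ \Big(\frac\delta{8d}\Big)^d\operatorname{vol}\mathcal E^\circ\cdot\operatorname{vol}\mathcal E=\Big(\frac\delta{8d}\Big)^d(\operatorname{vol}B)^2.\qquad∎$$

For positive numbers, write $s\approx_\lambda s'$ if $1/\lambda\le s/s'\le\lambda$. Call $x,x'$ *row-close* if $g(x,y)\approx_3g(x',y)$ for all $y\in\Omega$. Call $y,y'$ *column-close* if $g(x,y)\approx_3g(x,y')$ for all $x\in\Omega$.

**Lemma 6 (incidence bound).** Let $K\ge1$ be a constant. Let $U,V\subset B$ be finite sets such that no two points of $U$ are row-close and no two points of $V$ are column-close. Then the set
$$I=\{(u,v)\in U\times V:\ g(u,v)\le K\delta\}$$
has size $O(\delta^{-d/2})$. The implied constant depends only on $d$ and $K$.

*Proof.* If $M(u)$ and $M(u')$ share a point, then $u$ and $u'$ are row-close by Lemma 5(i). So the sets $M(u)$, $u\in U$, are pairwise disjoint. Likewise the sets $N(v)$, $v\in V$, are pairwise disjoint. Hence the products $M(u)\times N(v)$ are pairwise disjoint.

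For $(u,v)\in I$, two applications of Lemma 5(i) give $G\le\frac94K\delta$ on $M(u)\times N(v)$. By Lemma 5(ii), Lemma 4 and (2),
$$|I|\,c^2\delta^{2d}\ \le\ \iint_{\{G\le 9K\delta/4\}}\mu(x)\nu(y)\,dx\,dy\ \le\ O(\delta^{d/2})\,\|\mu\|_2\|\nu\|_2\ =\ O(\delta^{3d/2}).\qquad∎$$

## 3. Decomposing and fattening

**Lemma 7.** There are constants $A,K\ge1$, depending only on $d$, for which the following holds. Given $H$ and $\delta$, in time $O(|H|\,\delta^{-3d})$ one can compute

- finite sets $U,V\subset B$;
- maps $\pi:B\to U$ and $\sigma:B\to V$, which can be evaluated in $O(1)$ time and are the identity on $U$ and on $V$, respectively;
- a bipartite graph $E\subseteq U\times V$ with $|E|\le A\delta^{-d/2}$.

For all $x,y\in B$ they satisfy:

(a) if $G(x,y)=0$, then $(\pi(x),\sigma(y))\in E$;

(b) if $(\pi(x),\sigma(y))\in E$, then $G(x,y)\le K\delta$.

*Proof.* Let $\Gamma=\Omega\cap\frac{\delta}{100d}\mathbb Z^d$, so that $|\Gamma|=O(\delta^{-d})$. For $x\in\Omega$, let $[x]\in\Gamma$ be obtained by rounding each coordinate toward zero. Then $|x-[x]|\le\delta/100$, and $[x]\in B$ whenever $x\in B$.

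Evaluate $\psi$ on $\Gamma$. For $x,y\in\Gamma$ tabulate
$$\tilde g(x,y)=\delta+\psi(y)-x\cdot y-\min_{y'\in\Gamma}\big(\psi(y')-x\cdot y'\big).$$
Minimizing over $\Gamma$ instead of $\Omega$ changes the minimum by at most $3\delta/100$. By (G1), rounding both arguments changes $g$ by at most $8\delta/100$. Since $g\ge\delta$,
$$\tilde g([x],[y])\approx_2 g(x,y)\qquad\text{for all }x,y\in\Omega. \tag{5}$$

Call $x,x'\in\Gamma\cap B$ *similar* if $\tilde g(x,y)\approx_{12}\tilde g(x',y)$ for all $y\in\Gamma$. Greedily choose a maximal set $U\subseteq\Gamma\cap B$ of pairwise dissimilar points. By (5), row-close grid points are similar, so no two points of $U$ are row-close.

Assign each point of $\Gamma\cap B$ to a similar point of $U$, assigning points of $U$ to themselves. Let $\pi(x)$ be the point assigned to $[x]$. Define $V$ and $\sigma$ in the same way in the second variable. Two applications of similarity, together with (5), give
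$$\tilde g(\pi(x),\sigma(y))\approx_{288}g(x,y)\qquad\text{for all }x,y\in B .$$

Let $E=\{(u,v)\in U\times V:\tilde g(u,v)\le288\delta\}$ and $K=288^2$. Properties (a) and (b) follow. Every edge also satisfies $g(u,v)\le K\delta$, so Lemma 6 bounds $|E|$. The total time is $O(|H||\Gamma|+|\Gamma|^3)$. ∎

The next lemma fattens a family of functions and a query region together. The greedy choice of basis is as in Barequet and Har-Peled [10].

**Lemma 8.** Let $H'$ be a finite nonempty family of affine functions, let $y_0\in Y\subseteq\mathbb R^d$, and let $\omega>0$. Suppose that
$$|(x_h-x_{h'})\cdot(y-y_0)|\le\omega\qquad\text{for all }h,h'\in H',\ y\in Y.$$
Put $\kappa=d2^d$. From $H'$, $y_0$ and $\omega$ one can compute in time $O(|H'|)$ an affine map $\rho$ with $\rho(Y)\subseteq B$, and affine functions $\hat h$ $(h\in H')$ with slopes in $B$, such that
$$h(y)-\kappa\omega\,\hat h(\rho(y))\quad\text{does not depend on }h .$$

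*Proof.* Let $x_0$ be one of the slopes, and let $Z=\{x_h-x_0:h\in H'\}$. Choose a basis $z_1,\dots,z_r\in Z$ of $\operatorname{span}Z$ greedily: $z_j$ maximizes over $Z$ the distance $D_j(\cdot)$ to $\operatorname{span}(z_1,\dots,z_{j-1})$.

Write $z=x_h-x_0=\sum_jt_jz_j$. Since $D_j$ is a seminorm,
$$|t_j|\,D_j(z_j)=D_j\Big(z-\sum_{i>j}t_iz_i\Big)\le\Big(1+\sum_{i>j}|t_i|\Big)D_j(z_j).$$
Downward induction gives $|t_j|\le2^{r-j}$. Hence $\hat x_h=2^{-d}(t_1,\dots,t_r,0,\dots,0)$ lies in $B$. Define
$$\rho(y)=\frac1{d\omega}\big(z_1\cdot(y-y_0),\dots,z_r\cdot(y-y_0),0,\dots,0\big),\qquad \hat h(s)=\hat x_h\cdot s+\frac{h(y_0)}{\kappa\omega}.$$
The hypothesis gives $\rho(Y)\subseteq B$. Direct substitution gives $h(y)-\kappa\omega\,\hat h(\rho(y))=x_0\cdot(y-y_0)$. ∎

## 4. Proof of Theorem 3

We define a tree $\mathcal D(H;a,b)$ for integers $a,b\ge0$. The parameter $a$ is a budget for space, and $b$ is a budget for query time. Put $k=a+b$.

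**Construction.** If $k=0$, store a function maximizing $h(0)$ and return it for every query. Since slopes and queries lie in $B$, the error is at most 2.

If $k\ge1$, apply Lemma 7 with $\delta=4^{-k}$, so that $|E|\le A2^{dk}$. Ignore isolated vertices of $U$. Call a remaining vertex $u\in U$ *light* if $a\ge1$ and $\deg u\le A2^{da}$. Otherwise call it *heavy*. Then:

- If $a=0$, there are no light vertices.
- If $b=0$, there are no heavy vertices.
- There are at most $A2^{db}$ heavy vertices. For $a\ge1$ this follows from the degree threshold. For $a=0$ it follows from $|E|\le A2^{db}$.

We create the following subproblems, omitting those that contain no functions.

1. For each $v\in V$, a subproblem with budgets $(a-1,b)$:
$$H_v=\{h\in H:\pi(x_h)\text{ is a light neighbor of }v\},\qquad Y_v=\{y\in B:\sigma(y)=v\}.$$
2. For each heavy $u$, a subproblem with budgets $(a,b-1)$:
$$H_u=\{h\in H:\pi(x_h)=u\},\qquad Y_u=\{y\in B:\sigma(y)\text{ is a neighbor of }u\}.$$

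Let $(H',Y)$ be any of these subproblems. Take $y_0=v$ in the first case, and let $y_0$ be any neighbor of $u$ in the second. In both cases $y_0\in Y$.

By Lemma 7(b), $0\le G(x_h,y)\le K\delta$ for all $h\in H'$ and $y\in Y$. By (G3), the hypothesis of Lemma 8 holds with $\omega=2K\delta$. Store the map $\rho$, and build a child recursively on $\{\hat h:h\in H'\}$ with the stated budgets. Also store the table for $\sigma$ and, for each $v$, the list of its heavy neighbors.

**Query.** Given $y\in B$, compute $v=\sigma(y)$. Visit the child for $v$ and the children for the heavy neighbors of $v$, where these exist. The point $y$ lies in the region $Y$ of each visited child, so we may query that child with its own $\rho(y)\in B$. Among the functions of $H$ that correspond to the answers, return one with the largest value at $y$.

**Error.** Let $e_k$ be the worst-case error when $a+b=k$. Let $h^*\in H$ attain the maximum at $y$. By (1) and Lemma 7(a), $u=\pi(x_{h^*})$ is adjacent to $v$. Whether $u$ is light or heavy, $h^*$ belongs to a visited child. By Lemma 8, $e_k\le2\kappa K4^{-k}e_{k-1}$. Therefore
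$$e_k\le 2\,(2\kappa K)^k\,2^{-k(k+1)}. \tag{6}$$

**Space and preprocessing.** Let $s(a,b)$ be the largest number of nodes whose families contain a copy of one given function. A function in a light class passes to at most $A2^{da}$ children. A function in a heavy class passes to one child. So $s(0,0)=1$ and
$$s(a,b)\le1+\max\{A2^{da}s(a-1,b),\ s(a,b-1)\},$$
where terms with a negative argument are zero. Induction gives
$$s(a,b)\le(A+1)^k\,2^{d\,a(a+1)/2}.$$
Each node has a nonempty family, and costs time and space $2^{O(k)}$ per member of that family. The total is therefore
$$n\,2^{d\,a(a+1)/2+O(k)}. \tag{7}$$

**Query time.** The query time is proportional to the number of visited nodes. If $t(a,b)$ is the largest such number, then
$$t(a,b)\le1+t(a-1,b)+A2^{db}\,t(a,b-1).$$
Induction gives
$$t(a,b)\le(A+2)^k\,2^{d\,b(b+1)/2}. \tag{8}$$

**Parameters.** Let $L=\log_2(1/\varepsilon)$. By (6), some $k=\sqrt L+O(1)$ gives $e_k\le\varepsilon$. Take $a=\lfloor\theta k\rfloor$ and $b=k-a$. Then
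$$a(a+1)=\theta^2L+O(\sqrt L),\qquad b(b+1)=(1-\theta)^2L+O(\sqrt L).$$
Substituting into (7) and (8) proves Theorem 3. ∎

## 5. Proof of Theorem 1

Translate and scale so that $S\subset[0,1)^d$. A *dyadic cube* is a set $Q=2^j(i+[0,1)^d)$ with $j\in\mathbb Z$ and $i\in\mathbb Z^d$. Its side length is $\ell(Q)=2^j$.

We use two standard structures. Each has size $O(n)$ and is built deterministically in time $O(n\log n)$.

- The structure of [9] returns, in time $O(\log n)$, a point of $S$ within distance $2\operatorname{dist}(q,S)$ of a query $q$.
- The compressed quadtree [15, Ch. 2] has the points of $S$ as leaves. An internal node $w$ is labeled by the smallest dyadic cube $Q_w$ containing its points. Its children, at least two in number, correspond to the nonempty dyadic subcubes of $Q_w$ of half the side. Given a dyadic cube $Q$, in time $O(\log n)$ one can find the node with point set $S\cap Q$, or report that this set is empty.

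### Local samples

Fix a positive integer $m=O(\log\frac1\varepsilon)$. For a dyadic cube $Q$, let $R(Q)$ contain one point of $S$ from each nonempty dyadic subcube of side $2^{-m}\ell(Q)$. Call $Q$ *rich* if $|R(Q)|\ge2$.

**Lemma 9.** We have $\sum_{Q\text{ rich}}|R(Q)|\le2mn$. Given the compressed quadtree, all these sets can be computed in time $O(mn)$.

*Proof.* Call an internal node $w$ *active for $Q$* if $Q_w\subseteq Q$ and $\ell(Q_w)>2^{-m}\ell(Q)$. Each internal node is active for exactly $m$ cubes. A cube is rich exactly when some node is active for it.

For a rich cube $Q$, the active nodes form a subtree rooted at the node for $S\cap Q$. The inactive children of active nodes correspond one-to-one to the nonempty subcubes of side $2^{-m}\ell(Q)$. So we obtain $R(Q)$ by traversing this subtree and taking one stored point from each inactive child. The quadtree has fewer than $2n$ edges, and each edge is traversed for at most $m$ cubes. ∎

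### The data structure

Choose $m$ with $2^{-m}\le\varepsilon/(8d)$. For each rich cube $Q$ with center $o$, put $s=2d\,\ell(Q)$. For $p\in R(Q)$ define
$$x_p=(p-o)/s\in B,\qquad h_p(y)=x_p\cdot y-|x_p|^2/2 .$$
For $y=(q-o)/s$ we have
$$|q-p|^2=s^2\big(|y|^2-2h_p(y)\big). \tag{9}$$
Build the structure of Theorem 3 on these functions, with error $\eta=\varepsilon/(128d^2)$. Store it at the node for $S\cap Q$, indexed by $\ell(Q)$. Lemma 9 gives the claimed space and preprocessing bounds.

### Queries

Let $\Delta=\operatorname{dist}(q,S)$. Find a point of $S$ at distance $r\in[\Delta,2\Delta]$ from $q$. If $r=0$, return it. Otherwise let $\ell$ be the power of two with $r\le\ell<2r$.

At most $3^d$ dyadic cubes of side $\ell$ meet the closed ball of radius $r$ about $q$. We take one candidate from each such cube that contains points of $S$. If the cube is rich, query its structure with $y=(q-o)/s$. This point lies in $B$, because $|q-o|\le \ell+\sqrt d\,\ell/2\le s$. If the cube is not rich, take any one of its points, which may serve as $R(Q)$. Return the closest candidate. The query time is as claimed.

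To prove correctness, consider the cube $Q$ of side $\ell$ that contains a nearest neighbor of $q$. Since $\ell<4\Delta$, some point of $R(Q)$ lies within distance
$$\Delta+\sqrt d\,2^{-m}\ell\le(1+\varepsilon/2)\Delta$$
of $q$. By (9) and $s<8d\Delta$, the candidate from $Q$ has squared distance at most
$$(1+\varepsilon/2)^2\Delta^2+2s^2\eta\ \le\ \big((1+\varepsilon/2)^2+\varepsilon\big)\Delta^2\ \le\ (1+\varepsilon)^2\Delta^2 .\qquad∎$$

## 6. Proof of Theorem 2

We use $\theta=1/2$ throughout, so both exponents equal $d/8$.

### (a) Closest pair and Hausdorff distance

Build the structure of Theorem 1 on each of the two sets, and query it with every point of the other set. The smallest distance returned approximates the closest pair. The largest approximates the Hausdorff distance.

To avoid the $n\log n$ term for the closest pair, first compute a 2-approximation $r$ in expected time $O(n)$ [17]. If $r=0$, we are done. Otherwise hash the points into a grid of side $\ell=r$. In each cell, apply Theorem 3 to the lifts (9) of all its red points, with error $\eta$ as above. Each blue point queries the at most $3^d$ cells that meet the ball of radius $r$ around it. The error calculation of Section 5 applies to the blue point of the closest pair.

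### (b) Diameter

Translate and scale so that $0\in S\subset B$ and some point of $S$ has norm 1. The diameter $D$ is then at least 1. Put $h_p(y)=|p|^2/2-p\cdot y$, so that $|p-q|^2=|q|^2+2h_p(q)$.

Apply Theorem 3 with error $\varepsilon/2$ and query every $q\in S$. The best pair found has squared distance at least $D^2-\varepsilon\ge(1-\varepsilon)^2D^2$.

### (c) Spanning trees

Reductions from spanning trees to proximity searching are classical; see [2, 4, 11]. We give one in which the $n\log n$ term stays additive. Put $\gamma=\varepsilon/(6d+12)$.

**Lemma 10.** Let $R$ be a set of $N\le\varepsilon^{-O(1)}$ points in a cube of side $\ell$. In time $O^*(N\varepsilon^{-d/8})$ one can compute a spanning tree of $R$ in which any two points $p,q$ are joined by a path whose edges have length at most $|p-q|+\gamma\ell$.

*Proof.* Assume $N\ge2$. Let $J=\lceil\log_{3/2}N\rceil$ and $\tau=\gamma\ell/J$. We grow a forest in rounds, as in Borůvka's algorithm.

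In each round, we find for every component $C$ an outgoing edge $e_C$ that is at most $\tau$ longer than its shortest outgoing edge. To do so, number the components in binary. For each bit position and bit value, build the structure of Theorem 1 on the points whose component has that value, and query it with the remaining points. Relative error $\gamma/(Jd)$ suffices. Since $\log N=O(\log\frac1\varepsilon)$, a round costs $O^*(N\varepsilon^{-d/8})$.

The edges $e_C$ define a graph of outdegree one on the components. Such a graph can be properly 3-colored in linear time. Add $e_C$ for every $C$ in a largest color class. No added edge joins two components of that class. So the added edges form stars, and each such $C$ is touched only by its own edge. The number of components falls by at least a third, so there are at most $J$ rounds.

Give an edge $e$ added in round $j$ the cost $|e|-(J-j+1)\tau$. Give every other pair its length as its cost. Suppose $e_C$ is added in round $j$. Any other edge $f$ leaving $C$ is not added in rounds $1,\dots,j$. Its cost is therefore at least
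$$|f|-(J-j)\tau\ \ge\ |e_C|-(J-j+1)\tau .$$
Thus each added edge is a cheapest edge leaving a current component. By the cut rule, the result is a minimum spanning tree for these costs.

Every edge on the tree path from $p$ to $q$ consequently has cost at most that of $pq$, which is at most $|p-q|$. So its length is at most $|p-q|+J\tau$. ∎

We use Chan's shifting lemma [12]. It provides $O(d)$ explicit translations such that any two distinct points $p,q\in[0,1)^d$ lie, after one of these translations, in a common dyadic cube of side at most $(2d+4)|p-q|$.

For each translation of $S$, apply Lemma 9 with $\sqrt d\,2^{-m}\le\gamma$. Then apply Lemma 10 to $R(Q)$ for every rich cube $Q$, noting that $|R(Q)|\le 2^{md}=\varepsilon^{-O(1)}$. Let $\mathcal G$ be the union of all these trees, viewed as a graph on $S$. It has $O(mn)$ edges and is computed within the claimed time.

We claim that any $p,q\in S$ are joined in $\mathcal G$ by a path whose edges have length at most $(1+\varepsilon)|p-q|$. We use induction on $|p-q|$. The case $p=q$ is trivial.

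Otherwise take the cube $Q$ given by the shifting lemma, so that $\gamma\ell(Q)\le\varepsilon|p-q|/3$. Let $p',q'\in R(Q)$ represent the subcubes containing $p$ and $q$. Then $|p-p'|$ and $|q-q'|$ are at most $\varepsilon|p-q|/3$. By induction, $p$ is joined to $p'$, and $q$ to $q'$, by edges shorter than $|p-q|$. If $p'\ne q'$, then $Q$ is rich, and its tree joins $p'$ to $q'$ by edges of length at most
$$|p'-q'|+\gamma\ell(Q)\le(1+\varepsilon)|p-q|.$$
This proves the claim.

Finally, compute a minimum spanning tree $T$ of $\mathcal G$ in time $O(mn+n\log n)$ [14]. Let $\lambda_i$ be the length of the $i$-th shortest edge of a Euclidean minimum spanning tree of $S$. By the claim, the edges of $\mathcal G$ of length at most $(1+\varepsilon)\lambda_i$ leave at most $n-i$ components. Hence $T$ has at least $i$ edges of length at most $(1+\varepsilon)\lambda_i$. ∎
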